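\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\lis}{\mathsf{lis}}
\newcommand{\lcs}{\mathsf{lcs}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Plain}{\textsc{Plain}}
\newcommand{\Even}{\textsc{Even}}
\newcommand{\Count}{\textsc{Count}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{challenge}[theorem]{Challenge}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Streaming Approximation Algorithms for LIS and LCS\\ Below the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The length of the longest increasing subsequence (\textsf{LIS}) of a stream of $n$ numbers can be approximated within $1+\epsilon$ in one pass and $\widetilde O(\sqrt n)$ space, and deterministic algorithms cannot do better. Whether randomness helps has been open since 2007. We show that it does, by giving two randomized one-pass algorithms.
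\begin{itemize}
\item An $n^{o(1)}$-approximation in space $n^{o(1)}$. Deterministic algorithms need $n^{1/2-o(1)}$ bits for this task.
\item A $(1+o(1))$-approximation in $\sqrt n/2^{(\log n)^{\Omega(1)}}$ bits. Deterministic algorithms need $\Omega(\sqrt n)$ bits for this task.
\end{itemize}
The same bounds hold for the longest common subsequence (\textsf{LCS}) when one string is streamed and the other is available offline. The main tool for the first algorithm is a filter that decides, from a sparse sample of the past, which ranges of values are worth watching. When too many ranges survive the filter, we prove that the survivors themselves contain a long increasing subsequence.
\end{abstract}

\section{Introduction}

Patience sorting computes the length $\lis$ of the longest increasing subsequence in a single scan. It remembers one value for every attainable length, so its memory is as large as the answer. Exact computation in one pass needs $\Omega(n)$ bits even with randomness~\cite{GJKK07,SW07}. Sublinear resources therefore require approximation.

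For running time there has been steady progress. Write $\lis=\lambda n$. Saks and Seshadhri~\cite{SS17} obtained a $(1+\epsilon)$-approximation in polylogarithmic time for constant $\lambda$. Rubinstein, Seddighin, Song and Sun~\cite{RSSS19} handled every $\lambda$ in truly sublinear time, with a loss of $O(\lambda^{-3})$. Andoni, Nosatzki, Sinha and Stein~\cite{ANSS22} reduced the loss to $n^{o(1)}$ and the time to $n^{o(1)}/\lambda$.

For one-pass memory the upper bound has stayed at $\sqrt n$. Gopalan, Jayram, Krauthgamer and Kumar~\cite{GJKK07} gave a deterministic $(1+\epsilon)$-approximation that stores $O(\sqrt{n/\epsilon})$ values. G\'al and Gopalan~\cite{GG10} and Erg\"un and Jowhari~\cite{EJ08} proved that deterministic algorithms need $\Omega(\sqrt n)$ bits. Chakrabarti~\cite{Cha12} showed that the communication problems behind these proofs are easy for randomized protocols. G\'al, Kol, Saxena and Yu~\cite{GKSY26} recently extended the lower bound, up to logarithmic factors, to randomized algorithms whose coins are visible to an adaptive adversary. They describe the ordinary randomized case as one of the few longstanding open problems of one-pass streaming: no randomized algorithm was known to improve on the deterministic one.

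The sublinear-time algorithms do not close this gap, even if a subpolynomial loss is accepted. Storing their samples takes about $n/\lis$ words and patience sorting takes $\lis$ words, so the better of the two again needs $\sqrt n$ in the worst case.

The same barrier appears for \textsf{LCS} in the asymmetric streaming model of Saks and Seshadhri~\cite{SS13}, where one string is streamed and the other can be read freely. Over general alphabets, the best known $(1+\epsilon)$-approximation uses $\widetilde O(\sqrt n/\epsilon)$ space~\cite{CFH21}; see also~\cite{LZ21}.

\subsection{Our Results}

Our main result removes the polynomial from the space bound altogether.

\begin{theorem}[Main Theorem, formally stated as Theorem~\ref{thm:main}]
A randomized one-pass algorithm approximates \textsf{LIS} within a factor $n^{o(1)}$ in space $n^{o(1)}$.
\end{theorem}

The saving comes from randomness, and the weaker approximation alone does not allow it. By a cut-and-paste argument (Theorem~\ref{thm:det}), a deterministic $\alpha$-approximation needs $\Omega(\sqrt n/\alpha)$ bits.

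Our second result concerns the regime in which the question was first asked.

\begin{theorem}[formally stated as Theorem~\ref{thm:near}]
A randomized one-pass algorithm approximates \textsf{LIS} within a factor $1+o(1)$ using $\sqrt n/2^{(\log n)^{\Omega(1)}}$ bits.
\end{theorem}

So the lower bounds of~\cite{GG10,EJ08,GKSY26} fail for ordinary randomized algorithms for every fixed $\epsilon>0$, even up to polylogarithmic factors.

\begin{corollary}[\textsf{LCS}, formally stated as Corollary~\ref{cor:lcs}]
Both results hold for \textsf{LCS} in the asymmetric streaming model.
\end{corollary}

We do not determine the randomized space complexity of constant-factor approximation. In particular, it remains open whether a factor $1+\epsilon$ is possible in space $n^{1/2-\Omega(1)}$.

\subsection{Preliminaries}

A stream consists of $n$ \emph{slots}. Each slot is blank or holds a value in $\{0,\dots,n-1\}$. Polynomially larger values are covered by appending blanks. The stream is fixed before the algorithm tosses its coins, and $n$ is known and sufficiently large. Increasing means strictly increasing. An \emph{$\alpha$-approximation} is a number in $[\lis/\alpha,\lis]$. Logarithms are binary.

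A \emph{dyadic} interval has the form $[i2^j,(i+1)2^j)$, and a dyadic rectangle is a product of two such intervals. We draw time horizontally and values vertically. A \emph{chain} is a sequence of rectangles, each lying entirely to the left of and below the next. Increasing subsequences inside the members of a chain can be concatenated.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $2^{-\Omega(\log^2n)}$. We take union bounds over polynomially many such events without comment.

\subsection{Techniques Overview}

\subsubsection{Summary of Previous Techniques}

The algorithm of~\cite{GJKK07} keeps the patience-sorting table only at a sparse set of lengths and updates it one block of the stream at a time. Each update loses one rounding step, so the table needs about as many entries as there are blocks. Balancing the number of blocks against their size gives $\sqrt n$.

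The sublinear-time algorithm of~\cite{RSSS19} lists candidate value ranges for each block, greedily packs them into chains called pseudo-solutions, and evaluates these on a few random blocks. The algorithm of~\cite{ANSS22} iterates this idea: either many candidates are genuine and some pseudo-solution is good, or the candidates can be thinned out. Its samples are arranged in a tree, as in the edit distance algorithm of Andoni, Krauthgamer and Onak~\cite{AKO10}. We use all three ideas in Step 2 below.

\subsubsection{Subpolynomial Space}

Cut the stream into $K=n^{o(1)}$ \emph{columns}. By recursion we can run a \emph{probe} on a column and an interval of values, which reports whether that rectangle holds a long increasing piece. Memory polynomial in $K$ is harmless. What matters is the average number of probes per column, because it multiplies across the levels of the recursion. It has to be $K^{o(1)}$.

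Suppose the solution consists of $H$ pieces. Sampling lets us ignore all but about a $1/H$ fraction of the columns, so we can afford about $H$ probes in each column that we read. But a column may hold far more than $H$ pieces, and the right one may be recognizable only much later.

\begin{challenge}
How can we choose about $H$ intervals in a column, knowing only a sparse sample of the earlier columns?
\end{challenge}

\paragraph{Step 0 (skeletons).} At a small loss, the solution can be arranged as a regular tree of nested dyadic boxes. There are few possible shapes for this tree, and we try them all.

\paragraph{Step 1 (sparsification via ranks).} We refine the intervals gradually and filter them after each refinement. The filter gives every piece a vector of ranks, which count the pieces that came before it in its neighborhood, horizontally and vertically, at every scale. It keeps only the pieces whose ranks are close to a guessed vector. A rank of about $q$ shows that about $q$ neighbors were present before filtering, and also that at most $q$ remain afterwards. Hence repeated filtering makes the ranks stabilize, and the survivors then form an almost regular pattern.

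If this pattern has at most $H$ pieces per column, we refine further. Otherwise we prove that some boxes are so crowded that they contain a long chain, and we stop looking inside them. The simplest case is a grid with more rows than columns in which most entries hold a piece: some diagonal then holds many pieces. Lemma~\ref{lem:crowded} is a multiscale form of this observation.

\paragraph{Step 2 (packing chains).} It remains to test whether the boxes certified in Step 1 form a long chain. We give a short weighted version of the pseudo-solution method for this purpose.

\paragraph{Step 3 (streaming implementation).} Steps 1 and 2 are analyzed as if every probe were run. We then show that their outcome depends only on probes that we can afford.

\subsubsection{Approximation Factor $1+o(1)$}

The second algorithm is independent of the first. The table of~\cite{GJKK07} records how many elements have been collected so far. If the solution took equally many elements from each of $M$ consecutive parts of the stream, we could demand a fixed quota from each part and would not need to count between them. This saves a factor close to $M$. At a random scale the solution is almost this even, except where it is very dense, and dense parts are cheap for the original algorithm. We impose quotas at $(\log n)^{\Omega(1)}$ random scales. Evenness at a random scale was used by Drucker~\cite{Dru13} for prediction. Mao and Rubinstein~\cite{MR26} used many random scales to save a factor of the same form in the running time for edit distance and \textsf{LCS}, and we borrow that idea.

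\section{Organization of the Paper}\label{sec:org}

Sections~\ref{sec:step0}--\ref{sec:step3} carry out Steps 0--3. Section~\ref{sec:near} presents the second algorithm, and Section~\ref{sec:det} the deterministic lower bound. Here we state the results formally and derive them from the lemmas of those sections. We have not optimized the exponents of $\log n$.

For the first algorithm put $T=\lfloor(\log n)^{1/25}\rfloor$. Keeping $T$ fixed, pad the stream so that $\log n$ is a multiple of $T^3$. Let
\[
K=n^{1/T},\qquad h=n^{1/T^3},\qquad\text{so that } K=h^{T^2}.
\]

\begin{definition}[tracker]
A \emph{tracker of height $s$} reads $K^s$ slots, with values in $\{0,\dots,n-1\}$, and outputs a number after each slot. It is \emph{$\alpha$-accurate} if on every input, w.o.p., each output is an $\alpha$-approximation for the prefix read so far.
\end{definition}

\begin{theorem}\label{thm:main}
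There is a randomized one-pass algorithm that w.o.p.\ approximates $\lis$ within a factor $2^{O(\log^{24/25}n)}$. Its space and its time per slot are $2^{O(\log^{24/25}n)}$.
\end{theorem}
\begin{proof}
A tracker of height $0$ reads one slot and is exact. Lemma~\ref{lem:accuracy} turns an $\alpha$-accurate tracker of height $s-1$ into an $\alpha K^{8/T}$-accurate tracker of height $s$. The tracker of height $T$ therefore reads the whole stream and is $K^8$-accurate. By Lemma~\ref{lem:space}, its space and time per slot are w.o.p.\ $K^{O(1)}$. We abort if this bound is exceeded. Finally, $\log K=O(\log^{24/25}n)$.
\end{proof}

\begin{theorem}\label{thm:near}
Let $m=\lfloor(\log n)^{1/20}\rfloor$. There is a randomized one-pass algorithm that uses $O(\sqrt n\,2^{-m/3})$ bits, never outputs more than $\lis$, and outputs at least $(1-7/m)\lis$ with probability at least $1-1/n$.
\end{theorem}
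\begin{proof}
Section~\ref{sec:near} gives a test for a guess $L'$. It uses $\sqrt n\,2^{-m/2}\log^{O(1)}n$ bits (Lemma~\ref{lem:near-space}). It passes only if $\lis\ge(1-6/m)L'$, and it passes with probability at least $1/2$ if $\lis\ge L'$ (Lemma~\ref{lem:near-test}). Run $O(\log n)$ independent tests for every power $L'\in[1,n]$ of $1+1/m$. Output $(1-6/m)L'$ for the largest guess that passes, or $0$ if none does.
\end{proof}

\begin{corollary}\label{cor:lcs}
Let $A$ and $B$ be strings of length $n$ over an alphabet of polynomial size, where $A$ is streamed and $B$ is available read-only. The approximation and space bounds of Theorems~\ref{thm:main} and~\ref{thm:near} hold for $\lcs(A,B)$.
\end{corollary}
\begin{proof}
Replace each letter of $A$ by the decreasing list of its positions in $B$. The new stream has length at most $n^2$, and its $\lis$ equals $\lcs(A,B)$~\cite{HS77}. Theorem~\ref{thm:main} applies to it directly.

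For Theorem~\ref{thm:near}, form the blocks of Section~\ref{sec:near} from letters of $A$. The test asks only one kind of question about a stored block: given $a$ and $q$, what is the least $b$ such that the block and $B[a+1..b]$ have a common subsequence of length $q$? The usual dynamic program answers this in space proportional to the block length.
\end{proof}

\section{Step 0: Skeletons}\label{sec:step0}

In Sections~\ref{sec:step0}--\ref{sec:step3} we build a tracker of height $s$ from an $\alpha$-accurate tracker of height $s-1$. The input is cut into $K$ columns of $K^{s-1}$ slots, and the horizontal coordinate of an element is its column.

Let $\nu$ be the power of two in $[\log^2n,2\log^2n)$. We use the parameters
\[
S=T^3+1,\quad J=T^{11},\quad R=2T^{14},\quad \beta=h^{1/T^3},\quad \theta=(4\log n)^{-3T^2R},\quad u=\Big\lfloor\frac{\theta h}{4T^2}\Big\rfloor .
\]
Let $g$ be the largest power of two that is at most $u/2^{T+1}$, and let $p=8\nu/g$. Call a quantity \emph{small} if it is at most $(\log n)^{O(T^{18})}$. Since $\log h\ge T^{22}$ and $\log\log n=O(\log T)$, small quantities are $h^{o(1)}$. The numbers $1/\theta$, $(h/g)^{T^2}$ and $(ph)^{T^2}$ are small. Thus $u$, $g$ and $1/p$ are all slightly less than $h$.

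\begin{definition}[setting, skeleton]
A \emph{setting} consists of an integer $1\le d\le T^2$ and powers of two
\[
1=X_0\le\dots\le X_d=K,\qquad 1\le Y_0\le\dots\le Y_d=n,\qquad 1\le k\le n .
\]
A \emph{window} of level $\rho$ is a dyadic interval of $X_\rho$ columns. A \emph{box} of level $\rho$ is a dyadic $X_\rho\times Y_\rho$ rectangle. Its \emph{children} are the boxes of level $\rho-1$ inside it. The unique box of level $d$ is the \emph{root}.

A \emph{skeleton} is a tree of boxes that starts at the root and in which each box of positive level has exactly $h$ children, forming a chain. Each of its $h^d$ leaves must contain an increasing subsequence of length $S(k-1)+1$.
\end{definition}

The number of settings is small.

\begin{lemma}\label{lem:skeleton}
Let $L>0$. Suppose some increasing subsequence has at least $L/2$ elements, with at most $L/h^2$ in each column. Then some setting with $kh^d\ge L/h^2$ has a skeleton.
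\end{lemma}
\begin{proof}
We use the following operation. Suppose we have $N$ groups of dyadic rectangles of one shape, each group lying to the left of and below the next. For each group choose powers of two $X,Y$ such that its horizontal span has length in $[X,2X)$ and its vertical span has length in $[Y,2Y)$. Nine dyadic $X\times Y$ rectangles cover the group. Select one that contains at least a ninth of its members. Keep only the groups with the most common pair $(X,Y)$. Their horizontal spans are disjoint and have length at least $X$, so an interval of length $X$ meets at most two of them, which are consecutive. The same holds vertically. Keeping every second group therefore leaves a chain of at least $N/(2(\log n+1)^2)$ selected rectangles of one shape.

By the pigeonhole principle there is a $c\le L/h^2$ such that $\Omega(L/(c\log n))$ columns each hold at least $c$ elements of the subsequence. Apply the operation with one group for each such column. It gives a chain of $N_0\ge L/(c\log^4n)\ge h^2/\log^4n$ rectangles of width one, each holding at least $c'=\lceil c/9\rceil$ elements. These form level $0$.

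Let $d$ be the largest integer with $(h\log^3n)^d\le N_0$. Then $1\le d\le T^2$, since $N_0\le K$. Given a chain of $N_\rho$ rectangles at level $\rho<d-1$, apply the operation to consecutive groups of $9h$. This gives a chain of at least $N_\rho/(h\log^3n)$ rectangles at level $\rho+1$, each containing at least $h$ rectangles of level $\rho$. At level $d-1$ at least $h$ rectangles remain. Starting from the root, choose $h$ children for every chosen box.

Let $k$ be the largest power of two that is at most $\lceil c'/S\rceil$. Then $S(k-1)+1\le c'$ and $k\ge c/(18S)$. By the choice of $d$,
\[
kh^d\ge\frac{cN_0}{18S\,h\,(\log^3n)^{d+1}}\ge\frac{L}{h^2}.\qedhere
\]
\end{proof}

For each setting the algorithm uses at most $R$ \emph{rounds} of sampling. In each round, every window of level below $d$ is \emph{marked} independently with probability $p$. Windows of different levels count as different objects. A column is \emph{$\rho$-visible} in a round if the windows of levels $0,\dots,\rho-1$ that contain it are all marked in that round. Every column is $0$-visible.

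Fix a skeleton and a set $\cT$ of its leaves. Call a leaf \emph{rich} if it is in $\cT$. Call a higher box of the skeleton rich if it has at least $u$ rich children. Call a leaf of $\cT$ \emph{late} if all its ancestors are rich, and each box on its path to the root, other than the root, has at least $u$ rich siblings to its left.

\begin{lemma}\label{lem:visible}
Suppose $|\cT|\ge\theta h^d$. Then at least half of $\cT$ is late, and the root is rich. Consider a round whose marks are independent of $\cT$. W.o.p.\ the following hold for every rich box, where $\rho$ is its level.
\begin{enumerate}
\item If $\rho\ge1$, at least $2\nu$ of its first $u$ rich children have marked windows.
\item It contains a leaf of $\cT$ in a $\rho$-visible column.
\end{enumerate}
\end{lemma}
\begin{proof}
A leaf of $\cT$ that is not late lies in one of the first $u$ rich children of some box of the skeleton. (If it has an ancestor that is not rich, take the lowest one.) The boxes of one level account for at most $uh^{d-1}$ such leaves, and $duh^{d-1}\le\theta h^d/2$. This proves the first claim. The children in a chain have distinct windows and $pu\ge8\nu$, so item 1 follows from Fact~\ref{fact:chernoff}. Item 2 follows from item 1 by induction on $\rho$.
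\end{proof}

\section{Step 1: Sparsification via Ranks}\label{sec:step1}

Fix a setting. In this section and the next we ignore the cost of the computation.

\subsection{Cells and probes}

Let $y_i=\max\{n/h^i,Y_0\}$ for $i=0,1,\dots$, up to the first index with $y_i=Y_0$. These indices are the \emph{stages}, and there are at most $S$ of them. A \emph{cell} of stage $i$ is the product of a column and a dyadic interval of length $y_i$. For $i\ge1$ its \emph{parent} is the cell of stage $i-1$ that contains it. Each cell is the parent of at most $h$ cells.

Every cell has its own independent tracker of height $s-1$, called its \emph{probe}. The probe reads the column of the cell. It treats as blank all values outside the cell and all slots before its start. It \emph{signals} the first time its output is at least $k/\alpha$. A probe of stage $0$ starts at the first slot of its column. Any other probe starts at the slot at which the probe of its parent signals, and it reads that slot too.

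A cell is \emph{live} if its probe starts and signals. The live cells of one stage are ordered by the time of their signals, with ties broken by value. Nothing in this subsection depends on the marks.

\begin{lemma}\label{lem:probes}
W.o.p.\ every live cell contains an increasing subsequence of length at least $k/\alpha$, and every cell that contains a leaf of a skeleton is live.
\end{lemma}
\begin{proof}
The input of a probe is independent of its own coins, so w.o.p.\ all outputs of all probes are $\alpha$-approximations. This gives the first claim. For the second, take an increasing subsequence of length $S(k-1)+1$ in the leaf. By induction on $i$, the probe of the stage-$i$ cell containing the leaf starts no later than element number $i(k-1)+1$. Hence it signals no later than element number $(i+1)(k-1)+1$.
\end{proof}

\subsection{The filter}

Fix a stage, with cells of height $y$. For a cell $e$, let $w_\rho(e)$ be the window of level $\rho$ containing its column. Let $I_\rho(e)$ be the dyadic interval of length $\max\{y,Y_\rho\}$ containing its values. At level $\rho$ the cell lies in
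\[
\text{the \emph{tile} } w_\rho(e)\times I_\rho(e),\qquad
\text{the \emph{slab} } w_{\rho-1}(e)\times I_\rho(e),\qquad
\text{the \emph{segment} } w_0(e)\times I_\rho(e).
\]
Slabs and segments are used for $1\le\rho\le d$. A tile of level $\rho$ is cut by vertical lines into slabs of level $\rho$. Each of these is cut by horizontal lines into tiles of level $\rho-1$. Tiles of level $0$ are cells. If $y\le Y_\rho$, the tiles of level $\rho$ are exactly the boxes of level $\rho$.

\begin{definition}[ranks and types]\label{def:type}
Fix a set $E$ of live cells of this stage, and a round. A tile of level $\rho$ is \emph{seen} if it contains a cell of $E$ in a $\rho$-visible column. It becomes seen at the first such cell. A slab of level $\rho$ is seen if one of its tiles of level $\rho-1$ is seen. For $e\in E$ and $1\le\rho\le d$ we define three ranks.
\begin{itemize}
\item $a_\rho(e)$ is the number of slabs in the level-$\rho$ tile of $e$ that lie to the left of the slab of $e$, are seen, and have a marked window.
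\end{itemize}
If $a_\rho(e)<2\nu$ for some $\rho$, then $e$ has no type. Otherwise every tile of $e$ becomes seen no later than $e$, and we continue.
\begin{itemize}
\item $b_\rho(e)$ is the position of the level-$(\rho-1)$ tile of $e$ among the seen tiles of its level-$\rho$ slab, in the order in which they become seen.
\item $q_\rho(e)$ is the position of $e$ among the cells of $E$ in its level-$\rho$ segment.
\end{itemize}
Positions start at $1$. The \emph{type} of $e$ is the vector $(x_\rho,b_\rho,q_\rho)_{\rho=1}^d$ obtained by rounding $a_\rho(e)/p$, $b_\rho(e)$ and $q_\rho(e)$ down to powers of two.
\end{definition}

All coordinates of a type lie in $[1,n]$, and $x_\rho\ge1/p$. There are at most $(2\log n)^{3T^2}$ types. Each stage has $J$ rounds of its own.

\begin{definition}[plan]
A \emph{plan} specifies a last stage, a level $r\in\{0,\dots,d\}$, and types $\tau_1,\dots,\tau_J$ for every stage up to the last. In each of these stages it defines sets $E_0\supseteq E_1\supseteq\dots\supseteq E_J$.
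\begin{itemize}
\item In stage $0$, the set $E_0$ consists of all live cells. In a later stage it consists of the live cells whose parent is in the set $E_J$ of the previous stage.
\item $E_j$ consists of the cells of $E_{j-1}$ whose type, computed for the set $E_{j-1}$ and round $j$ of the stage, is $\tau_j$.
\end{itemize}
The cells of $E_J$ in the last stage are the \emph{survivors} of the plan.
\end{definition}

The number of plans is small. All plans of a setting share the same probes and marks. We say that a rectangle \emph{meets} a set of cells if it contains one of them.

\begin{lemma}[ranks give two-sided bounds]\label{lem:bounds}
W.o.p.\ the following hold for every plan, stage, round $j$ and level $\rho\ge1$. Here $\tau_j=(x_\rho,b_\rho,q_\rho)_\rho$, and the tile, slab and segment in question have level $\rho$.
\begin{itemize}
\item[$(U_j)$] Every tile has at most $6x_\rho$ slabs that meet $E_j$. Every slab has at most $b_\rho$ tiles of level $\rho-1$ that meet $E_j$. Every segment has at most $q_\rho$ cells of $E_j$.
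\item[$(L_j)$] A tile that meets $E_j$ has at least $x_\rho/4$ slabs that meet $E_{j-1}$. A slab that meets $E_j$ has at least $b_\rho$ tiles of level $\rho-1$ that meet $E_{j-1}$. A segment that meets $E_j$ has at least $q_\rho$ cells of $E_{j-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
The claims about $b_\rho$ and $q_\rho$ hold because a range $[b,2b)$ contains $b$ positions, each at least $b$.

Fix a tile of level $\rho$. Which of its slabs are seen depends only on $E_{j-1}$ and on the marks of round $j$ at levels below $\rho-1$. The windows of the slabs have level $\rho-1$, so their marks in round $j$ are independent of this information. By Fact~\ref{fact:chernoff}, w.o.p.\ for every $N$, the number of marked windows among the first $N$ seen slabs is between $pN/2-\nu$ and $2pN+\nu$.

Let $e\in E_j$ lie in the tile, with $N$ seen slabs to the left of its own. We have $2\nu\le px_\rho\le a_\rho(e)<2px_\rho$, and so $x_\rho/4\le N\le5x_\rho$. The lower bound gives $(L_j)$. The slab of $e$ is itself seen, so it is among the first $5x_\rho+1$ seen slabs. This gives $(U_j)$.
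\end{proof}

Call a round $j\le J-2d-1$ of a stage \emph{stable} if, for all $j\le i\le j+2d+1$, we have $\tau_i\ge\tau_j/\beta$ in every coordinate.

\begin{lemma}\label{lem:stable}
Assume the conclusion of Lemma~\ref{lem:bounds}, and consider a stage with $E_J\ne\emptyset$. Then each coordinate $q_\rho$ is nonincreasing from round to round, and some round is stable.
\end{lemma}
\begin{proof}
Compare $(L_{j+1})$ with $(U_j)$. From one round to the next, $b_\rho$ and $q_\rho$ cannot grow, and $x_\rho$ grows by a factor of at most $24$. Let $\Phi_j\in[1,n^{3d}]$ be the product of the coordinates of $\tau_j$. If $j\le J-2d-1$ is not stable, some $i\in(j,j+2d+1]$ satisfies
\[
\Phi_i\le24^{3d(2d+1)}\,\Phi_j/\beta\le\Phi_j/\sqrt\beta .
\]
Here we used $\log\beta=(\log n)/T^6\ge T^{19}$. Starting at $j=1$, such a jump can be made at most $6dT^6$ times. The jumps cover $O(T^{10})$ rounds, far fewer than $J$, so they end at a stable round.
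\end{proof}

\begin{definition}[admissible plan]
Let $y$ be the cell height in the last stage. A plan is \emph{admissible} if $\tau_J$ has $q_d\le h^d$ in every earlier stage, and one of the following holds.
\begin{enumerate}
\item $r=0$ and $y=Y_0$.
\item $r\ge1$ and $y\le Y_r$, and the last stage has a stable round whose type satisfies $q_r/h^r\ge q_\rho/h^\rho$ for all $1\le\rho\le r$.
\end{enumerate}
\end{definition}

Admissibility can be checked without looking at the input. A segment of level $d$ is a whole column. So in every stage of an admissible plan,
\begin{equation}\label{eq:load}
E_0\text{ has at most }h^{d+1}\text{ cells in each column.}
\end{equation}

\subsection{Guarantees of the sparsification}

\begin{lemma}[crowded boxes contain long chains]\label{lem:crowded}
Assume the conclusion of Lemma~\ref{lem:bounds}. For an admissible plan, every box of level $r$ that contains a survivor contains a chain of at least $h^{r-3}$ live cells.
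\end{lemma}
\begin{proof}
For $r=0$ the box is itself a live cell. Let $r\ge1$, and let $j$ be the stable round from the definition of admissibility, with $\tau_j=(x_\rho,b_\rho,q_\rho)_\rho$. Let $Z$ be the box, which is a tile of level $r$. Let $F$ be the set of cells of $E_{j+1}$ in $Z$, and put $N=\prod_{\sigma=1}^rx_\sigma b_\sigma$. We show that $F$ is large and that its antichains are short.

\medskip\noindent\textbf{The size of $F$.}
We claim that a tile of level $\rho$ that meets $E_{j+1+2\rho}$ contains at least $\prod_{\sigma\le\rho}\big(x_\sigma b_\sigma/(4\beta^2)\big)$ cells of $E_{j+1}$. This is clear for $\rho=0$. For $\rho\ge1$, stability and $(L_{j+1+2\rho})$ give at least $x_\rho/(4\beta)$ slabs that meet $E_{j+2\rho}$. By stability and $(L_{j+2\rho})$, each has at least $b_\rho/\beta$ tiles that meet $E_{j+2\rho-1}$. The claim follows by induction. Since $Z$ meets $E_J$,
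\begin{equation}\label{eq:size}
|F|\ge N/(4\beta^2)^d .
\end{equation}

\medskip\noindent\textbf{$F$ occupies few windows.}
For $1\le\rho\le r$, let $\omega_\rho$ be the number of windows of level $\rho-1$ that contain the column of a cell of $F$. Take such a window and such a cell. By stability and $(L_{j+1})$, the level-$r$ segment of the cell has at least $q_r/\beta$ cells of $E_j$. By $(U_j)$ they lie in at least $q_r/(\beta q_\rho)\ge h^{r-\rho}/\beta$ different segments of level $\rho$. So each of the $\omega_\rho$ windows carries at least $h^{r-\rho}/\beta$ slabs of level $\rho$ that lie in $Z$ and meet $E_j$.

By $(U_j)$ the total number of such slabs is at most $6^dx_\rho\prod_{\rho<\sigma\le r}x_\sigma b_\sigma$. Using $x_\sigma\ge1/p$ and $ph\ge1$, we obtain
\begin{equation}\label{eq:windows}
\omega_\rho\prod_{\sigma\le\rho}b_\sigma\ \le\ 6^d\beta\,h^{\rho-r}\frac{N}{\prod_{\sigma<\rho}x_\sigma}\ \le\ (6ph)^d\beta\,\frac{N}{h^{r-1}} .
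\end{equation}

\medskip\noindent\textbf{Antichains.}
Order the cells of $F$ by the relation ``to the left of and below'', and take an antichain. List its cells from left to right, and from top to bottom within a column. Along this list the columns never decrease and the value intervals never increase. Hence the list never returns to a tile, slab or window that it has left.

Let $n_\rho$ be the number of tiles of level $\rho$ that meet the antichain. Whenever the list enters a new slab of level $\rho$, it enters a new tile of level $\rho$ or a new window of level $\rho-1$. So it meets at most $n_\rho+\omega_\rho$ such slabs, and $(U_j)$ gives $n_{\rho-1}\le b_\rho(n_\rho+\omega_\rho)$. Since $n_r\le1\le\omega_r$, inequality~\eqref{eq:windows} bounds the size of the antichain by
\[
n_0\le\prod_{\sigma\le r}b_\sigma+\sum_{\rho=1}^r\omega_\rho\prod_{\sigma\le\rho}b_\sigma\le(d+1)(6ph)^d\beta\,\frac N{h^{r-1}} .
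\]
By~\eqref{eq:size} and Fact~\ref{fact:mirsky}, $F$ contains a chain of length at least
\[
\frac{h^{r-1}}{(d+1)(24ph)^d\,\beta^{2d+1}}\ge h^{r-3},
\]
because $(d+1)(24ph)^d$ is small and $\beta^{2d+1}\le h$.
\end{proof}

\begin{lemma}[some plan keeps the skeleton]\label{lem:plan}
Suppose the setting has a skeleton. W.o.p.\ there are an admissible plan and a set $\cT$ of at least $\theta h^d$ leaves, each contained in a survivor of the plan. Both are determined by the probes and the marks used in this section.
\end{lemma}
\begin{proof}
We choose the types one round at a time. We maintain a set $\cT$ of leaves, each contained in a cell of the current set. Initially $\cT$ consists of all leaves. By Lemma~\ref{lem:probes}, the invariant holds at the start and is preserved when a new stage begins.

Consider a round. Its marks are independent of the current $\cT$, so Lemma~\ref{lem:visible} applies. Let $e$ be the cell of a late leaf, and let $\rho\ge1$. The level-$\rho$ ancestor of the leaf lies in the level-$\rho$ tile of $e$. Its first $u$ rich children lie in distinct slabs to the left of the slab of $e$. These slabs are seen, by item 2 of the lemma. At least $2\nu$ of them have marked windows, by item 1. Hence $a_\rho(e)\ge2\nu$ for all $\rho$, and $e$ has a type.

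Choose the type that is most common among the late leaves, and keep only the late leaves of that type. The set $\cT$ shrinks by a factor of at most $(4\log n)^{3T^2}$. There are at most $R$ rounds, so $|\cT|\ge\theta h^d$ throughout.

At the end of a stage with cell height $y$, there are three cases. If $y=Y_0$, stop with $r=0$. Otherwise, if $\tau_J$ has $q_d\le h^d$, go to the next stage. In the remaining case take a stable round, which exists by Lemma~\ref{lem:stable}. By the same lemma its type has $q_d>h^d$. Stop with a level $r\ge1$ that maximizes $q_r/h^r$ for this type. Then $q_r>1$, so a segment of level $r$ holds more than one cell, and $y<Y_r$. The resulting plan is admissible.
\end{proof}

\section{Step 2: Packing Chains}\label{sec:step2}

Fix a setting and an admissible plan. Take one fresh round, and call a box of level $r$ \emph{good} if it contains a survivor whose column is $r$-visible in that round. By~\eqref{eq:load} there are at most $K^3$ good boxes.

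We now use fresh \emph{packing rounds} $i=0,\dots,T$ to compute weights $W_i(Z)$ for the boxes of levels $r,\dots,d$. The total number of rounds is at most $SJ+T+2\le R$. Put $g_i=2^ig$. At level $r$, the weight is $1$ for good boxes and $0$ for the others, in every round. For a higher box $Z$ we proceed as follows.
\begin{enumerate}
\item If $i=0$, call every child of $Z$ \emph{tight}.
\item If $i\ge1$, give each child $C$ the capacity $W_{i-1}(C)$. While there is a chain of $g_i$ children with positive remaining capacities, select one by a fixed rule. Its \emph{amount} is the least remaining capacity on it, and we subtract this amount from all its members. Let $P_i(Z)$ be the sum of the amounts. Call a child \emph{tight} if its capacity is zero at the end.
\item Set
\[
W_i(Z)=\frac4{pg_i}\sum_CW_i(C),
\]
where the sum is over the tight children whose window is marked in round $i$.
\end{enumerate}
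The plan is \emph{accepted} if $W_T(\text{root})\ge1$.

Both lemmas below rest on one observation. In any chain of $2g_i$ children of $Z$, at least $g_i$ are tight in round $i$, since otherwise the packing would not have stopped. They have distinct windows, and $pg_i\ge8\nu$. So Fact~\ref{fact:chernoff} gives:
\begin{itemize}
\item[$(*)$] If a chain of $2g_i$ children is chosen independently of the round-$i$ marks at their level, then w.o.p.\ at least $pg_i/4$ of its members appear in the sum that defines $W_i(Z)$.
\end{itemize}

\begin{lemma}\label{lem:accept}
If the setting has a skeleton, then w.o.p.\ some admissible plan is accepted.
\end{lemma}
\begin{proof}
Take the plan and the set $\cT$ from Lemma~\ref{lem:plan}. By Lemma~\ref{lem:visible}, the root is rich, and w.o.p.\ every rich box of level $r$ is good. A higher rich box has a chain of $u\ge2g_T$ rich children. By $(*)$ and induction on the level, every rich box has $W_T\ge1$.
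\end{proof}

\begin{lemma}\label{lem:reject}
Fix an admissible plan and all randomness outside the packing rounds. If every chain of good boxes has length at most $h^{d-r-1}K^{-6/T}$, then the plan is accepted with probability at most $2K^{-3}$.
\end{lemma}
\begin{proof}
For $0\le i<T$, let $\mathcal G_i$ be the event that $P_{i+1}(Z)\le W_i(Z)$ for every box $Z$ above level $r$. It is determined by rounds $0,\dots,i$.

We first show that $\mathcal G_i$ holds w.o.p. The chains selected at $Z$ in round $i+1$ have length $2g_i$. There are at most $K^3$ of them, since each exhausts a child that contains a good box. They are determined by the weights $W_i$ of the children, which depend only on marks below the level of the children. So $(*)$ applies to each of them. The amounts of the chains through a child $C$ add up to at most $W_i(C)$. Hence the sum that defines $W_i(Z)$ is at least $(pg_i/4)P_{i+1}(Z)$, as required.

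Let $\Lambda(Z)$ be the length of the longest chain of good boxes in $Z$. For $i\ge1$, let $\E_i$ denote expectation over round $i$, with the earlier rounds fixed. We claim that on $\mathcal G_{i-1}$, every box $Z$ of level $\rho\ge r$ satisfies
\begin{equation}\label{eq:decay}
\E_i\,W_i(Z)\le(4/g)^{\rho-r}\,\Lambda(Z)\,W_{i-1}(Z).
\end{equation}
This is clear for $\rho=r$. For $\rho>r$, the mark on the window of a child $C$ is independent of $W_i(C)$. By induction,
\[
\E_i\,W_i(Z)=\frac4{g_i}\sum_{C\text{ tight}}\E_i\,W_i(C)\le(4/g)^{\rho-r}\sum_{C\text{ tight}}\Lambda(C)\,W_{i-1}(C).
\]
For a tight child, $W_{i-1}(C)$ equals the total amount of the selected chains through $C$. Along any one chain the values $\Lambda(C)$ add up to at most $\Lambda(Z)$. So the last sum is at most $\Lambda(Z)P_i(Z)\le\Lambda(Z)W_{i-1}(Z)$, which proves~\eqref{eq:decay}.

Since $(4h/g)^d$ is small, the hypothesis gives $(4/g)^{d-r}\Lambda(\text{root})\le K^{-6/T}$. Also $W_0(\text{root})\le K^3$, because $4/(pg)\le1$. Applying~\eqref{eq:decay} for $i=T,\dots,1$ yields
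\[
\E\big[W_T(\text{root})\cdot\mathbf 1_{\mathcal G_0\cap\dots\cap\mathcal G_{T-1}}\big]\le K^{-6}\cdot K^3 .
\]
Markov's inequality completes the proof.
\end{proof}

\section{Step 3: The Streaming Implementation}\label{sec:step3}

Fix a setting. Call a window \emph{unused} if it is marked in no round. Call a column \emph{sampled} if at most $T$ of the windows of levels $0,\dots,d-1$ that contain it are unused.

A \emph{basic tracker} of height $s$ draws and stores all marks for all settings when it starts. It then does the following.
\begin{enumerate}
\item On every column it runs one tracker of height $s-1$, with no restriction on the values.
\item For each setting it runs probes in the sampled columns only. It starts the probe of stage $0$. When a cell signals, it computes to which sets $E_j$ of which admissible plans the cell belongs, and stores this. If the cell is in $E_J$ for an admissible plan that has a further stage, it starts the probes of the cells whose parent it is. Within a slot the stages are processed in increasing order.
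\item At the end of every column it runs Step 2 for every setting and admissible plan, treating the later columns as blank.
\item Its output is the largest of $0$, the outputs seen so far in item 1, and the numbers $kh^d/(\alpha K^{7/T})$ for the settings in which a plan has been accepted so far.
\end{enumerate}
The tracker of height $s$ runs $\nu$ independent basic trackers and outputs their median.

On a blank prefix all outputs are zero and no cell is live. So a probe that starts in the middle of its column need not be created before its start. Probes are discarded at the end of their column.

\begin{lemma}\label{lem:local}
Items 2 and 3 can be carried out, and their results agree with the definitions in Sections~\ref{sec:step1} and~\ref{sec:step2}.
\end{lemma}
\begin{proof}
By Definition~\ref{def:type}, the type of a cell $e$ depends only on the marks and on the cells of $E$ that come no later than $e$. In particular, blanking later columns does not affect it. Moreover, each cell on which it depends has, for some $\rho\ge0$, a $\rho$-visible column inside $w_\rho(e)$. Every unused window that contains such a column also contains the column of $e$. So if $e$ is in a sampled column, then so are all cells on which its type depends. The claim for item 2 follows by induction on time, stage and round.

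For item 3, let $Z$ be a box of level $\rho\ge r$. We claim that $W_i(Z)$ can be computed from the stored survivors whenever at most $T-i$ of the windows of levels $\rho,\dots,d-1$ that contain the window of $Z$ are unused. For $\rho=r$, the $r$-visible columns of that window are sampled, so we know whether $Z$ is good. For $\rho>r$, we need $W_{i-1}$ for all children if $i\ge1$, and $W_i$ for the children with marked windows. Both are available by induction. The claim applies to $W_T(\text{root})$. In this computation only boxes that contain a stored survivor have nonzero weight.
\end{proof}

\begin{lemma}[accuracy]\label{lem:accuracy}
If the tracker of height $s-1$ is $\alpha$-accurate, then the tracker of height $s$ is $\alpha K^{8/T}$-accurate.
\end{lemma}
\begin{proof}
Fix a prefix of the input, and let $L$ be its $\lis$. It suffices to show that a basic tracker is correct on this prefix with probability $1-o(1)$. The median is then correct w.o.p.\ on all prefixes.

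\textbf{Upper bound.} The outputs from item 1 are w.o.p.\ at most $L$. Apply Lemmas~\ref{lem:probes}, \ref{lem:crowded} and~\ref{lem:reject} to every setting, every admissible plan, and every truncation of the prefix at the end of a column. There are at most $K^2$ such triples. So with probability $1-o(1)$, every acceptance comes with a chain of more than $h^{d-r-1}K^{-6/T}$ good boxes. Each good box contains a chain of at least $h^{r-3}$ live cells, and each live cell contributes at least $k/\alpha$ elements. Hence
\[
L\ge h^{d-4}K^{-6/T}k/\alpha\ge kh^d/(\alpha K^{7/T}).
\]

\textbf{Lower bound.} Assume $L>0$ and fix a longest increasing subsequence. If some column holds at least $L/h^2$ of its elements, item 1 w.o.p.\ outputs at least $L/(\alpha h^2)$. Otherwise at least $L/2$ of its elements lie before the current column. By Lemma~\ref{lem:skeleton}, the input truncated there has a skeleton in a setting with $kh^d\ge L/h^2$. By Lemma~\ref{lem:accept}, a plan of this setting was w.o.p.\ accepted at the end of the previous column. In both cases the output is at least $L/(\alpha h^2K^{7/T})\ge L/(\alpha K^{8/T})$.
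\end{proof}

\begin{lemma}[space]\label{lem:space}
W.o.p.\ the tracker of height $T$ uses $K^{O(1)}$ space and $K^{O(1)}$ time per slot.
\end{lemma}
\begin{proof}
Apart from the trackers that it runs, a basic tracker stores its marks and its cells. By~\eqref{eq:load} this takes $K^{O(1)}$ bits. The weights in Step 2 are integer multiples of $(4/(pg_T))^d$ and are at most $K^3$, so they have polylogarithmic length. Thus its own computations take $K^{O(1)}$ time and space per slot. It remains to count the basic trackers that exist at one time.

Consider one basic tracker and one of its columns. By~\eqref{eq:load}, the number of basic trackers that it starts there is at most
\[
D=\nu\Big(1+\sum_{\text{settings}}\mathbf 1[\text{the column is sampled}]\cdot(\text{number of plans})\cdot Sh^{d+1}\Big).
\]
This bound depends only on its own marks, and $D\le K^2$. If $d>T$, the column is sampled with probability at most $2^d(Rp)^{d-T}$, which is $h^{T-d}$ times a small factor. If $d\le T$, the probability is at most $1\le h^{T-d}$. Therefore $\E D\le h^{T+2}$.

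Fix a slot of the stream. Let $M_s$ be the number of basic trackers of height $s$ started so far on the block of $K^s$ slots that contains it. Then $M_T=\nu$. List the basic trackers counted by $M_s$ in the order in which they start. Each draws fresh marks when it starts. So their bounds for the column containing our slot are the first $M_s$ terms of a sequence $D_1,D_2,\dots$ of independent copies of $D$. We always have $M_s\le\nu K^{2T}\le n^3$. By Fact~\ref{fact:chernoff}, w.o.p.\ $D_1+\dots+D_N\le2Nh^{T+2}+\nu K^2$ for all $N\le n^3$. Hence $M_{s-1}\le2h^{T+2}M_s+\nu K^2$, and for all $s$,
\[
M_s\le(T+1)\,\nu K^2\,(2h^{T+2})^T=K^{O(1)}.
\]
A union bound over the slots finishes the proof.
\end{proof}

\section{A $(1+o(1))$-Approximation in $o(\sqrt n)$ Space}\label{sec:near}

This section is independent of Sections~\ref{sec:step0}--\ref{sec:step3} and has its own notation. Let
\[
m=\lfloor(\log n)^{1/20}\rfloor,\qquad\delta=1/m^2,\qquad M=m^6,\qquad Z=2^m .
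\]
Let $W=M^D$ be the least power of $M$ with $W\ge\sqrt{nZ}$. Then $D\ge m^{19}$. Cut the stream into $W$ blocks of at most $\sqrt{n/Z}+1$ slots. We store one block at a time. The blocks are the leaves of a complete $M$-ary tree, and a node $v$ of level $\ell$ has $|v|=M^\ell$ blocks below it.

Split the levels $1,\dots,D$ into $2m+1$ consecutive ranges of almost equal length. For $j=1,\dots,m$, choose $\ell_j$ uniformly and independently from range number $2j$. Put $\ell_{m+1}=D+1$. This is all the randomness we use. The ranges are long enough that
\begin{equation}\label{eq:gap}
M^{\ell_1}\ge4Z/\delta\qquad\text{and}\qquad M^{\ell_{j+1}-1-\ell_j}\ge4Z/\delta\quad(1\le j\le m).
\end{equation}

\subsection{Jobs}

Fix a guess $L'$, and let $U=L'/W$. A \emph{job} runs on a node $v$. It has a \emph{density} $\sigma\ge\delta$ and the \emph{demand} $\sigma|v|$. It receives a start value $a$ and returns a value $b$ or $\infty$. A finite answer guarantees that $v$ contains an increasing subsequence of length at least $\sigma|v|U$ with values in $(a,b]$.

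Two of our three kinds of job keep a \emph{table}, indexed by numbers called \emph{credits}. An entry $b$ at credit $c$ means that the part of $v$ read so far has an increasing subsequence of length at least $cU$ in $(a,b]$. Initially credit $0$ has the entry $a$, and all other entries are $\infty$. A new entry replaces an old one if it is smaller. At the end the job returns the least entry whose credit is at least the demand.

\begin{description}
\item[$\Plain(\sigma)$.] This is a version of the algorithm of~\cite{GJKK07}. The credits are the multiples of $\delta\sigma$ up to the demand. For each block and each pair of credits $c<c'$, extend the entry that $c$ had before the block by $\lceil(c'-c)U\rceil$ elements of the block, ending as low as possible. Enter the result at $c'$. The table has $O(|v|/\delta)$ entries.

\item[$\Even_j(\sigma)$,] for $1\le j\le m$, runs on a node of level $\ell_j$. It runs $\Count_{j-1}(\sigma)$ on the $M$ children in turn. Each starts from the value returned by the previous one.

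\item[$\Count_j(\sigma)$,] for $0\le j\le m$, runs on a node of level $\ell_{j+1}-1$. For $j=0$ it is $\Plain(\sigma)$. For $j\ge1$, let $\mathcal D=\{\delta(1+\delta)^i:i\ge0\}\cap[\delta,W]$. The \emph{menu} consists of the jobs
\[
\Even_j(\sigma')\ \text{ for }\sigma'\in\mathcal D,\ \sigma'\le4Z,\qquad\text{and}\qquad\Plain(\sigma')\ \text{ for }\sigma'\in\mathcal D,\ \sigma'\ge Z .
\]
Process the descendants of level $\ell_j$ in order. On each, run the following in parallel. For every job on the menu, with demand $z$ say, and every multiple $c$ of $\delta z$ in $[0,\sigma|v|]$, start the job from the least entry whose credit is at least $c$. Enter its answer at credit $c+z$.
\end{description}

The \emph{test} runs $\Count_m(1-6/m)$ on the root with start value $-1$. It passes if the answer is finite. The guarantee of each job follows by induction from these definitions.

\begin{lemma}\label{lem:near-space}
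The test uses $\sqrt{n/Z}\,\log^{O(1)}n$ bits.
\end{lemma}
\begin{proof}
All jobs share the stored block, the current position, and scratch space proportional to a block. Let $\gamma_j$ be the largest number of further words per unit of demand used by a job $\Count_j(\sigma)$. Then $\gamma_0=O(\delta^{-2})$. A job $\Even_j$ of demand $z$ runs one job of demand $z/M$ at a time, so it uses at most $\gamma_{j-1}z/M+O(1)$ words.

Consider $\Count_j$ with $j\ge1$ and demand $z_0$, and put $s=M^{\ell_j}$. By~\eqref{eq:gap}, we have $4Zs\le z_0$, and every job on the menu has demand $z\ge\delta s\ge Z$. Such a job has at most $1+z_0/(\delta z)$ copies, each with one table entry.

There are $O(m^3)$ jobs $\Even_j$ on the menu, and each has $z\le z_0$. The copies of one of them use $O\big(z_0\gamma_{j-1}/(\delta M)+z_0/(\delta Z)\big)$ words. There are $O(\delta^{-1}\log n)$ jobs $\Plain$, and each has $z\ge Zs$. The copies of one of them use $O\big(s/\delta+z_0/(\delta^2Z)\big)=O\big(z_0/(\delta^2Z)\big)$ words. Thus
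\[
\gamma_j\le O(m^5/M)\,\gamma_{j-1}+Z^{-1}\log^{O(1)}n\le\gamma_{j-1}/2+Z^{-1}\log^{O(1)}n .
\]
So $\gamma_m\le Z^{-1}\log^{O(1)}n$. The root job has demand at most $W\le M\sqrt{nZ}$, which gives the bound.
\end{proof}

\subsection{Evenness at random scales}

Suppose $L=\lis\ge L'$, and fix an increasing subsequence of length $L$. For a node $v$ that holds $L_v$ of its elements, put $f_0(v)=L_vW/(L|v|)$. Then $L_v\ge f_0(v)|v|U$. The value of $f_0$ at a node is the average over its children, and it is $1$ at the root.

For $j=1,\dots,m$ and a node $v$ of level $\ell_j$, define
\[
f_j(v)=\begin{cases}f_0(v)&\text{if }f_0(v)>4Z,\\ \min\{f_{j-1}(v'):v'\text{ a child of }v\}&\text{otherwise.}\end{cases}
\]
Extend $f_j$ to the higher levels by averaging over children. By induction $f_j\le f_0$. The next lemma is an entropy form of the bound on total deviation across scales in~\cite{MR26}.

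\begin{lemma}\label{lem:even}
With probability $1-o(1)$ we have $f_m(\mathrm{root})\ge1-1/m$.
\end{lemma}
\begin{proof}
Fix $\ell_1,\dots,\ell_{j-1}$ and write $f=f_{j-1}$. Let $Y=4ZM$. Let $\varphi(y)=y\ln y$ on $[0,Y]$, continued beyond $Y$ by its tangent line. This function is convex, and $-1\le\varphi(y)\le y(1+\ln Y)$. Let $\Phi(\ell)$ be the average of $\varphi(f(v))$ over the nodes of level $\ell$. The average of $f$ over a level is at most $1$. So $\Phi$ is nonincreasing and its values lie in an interval of length $O(m)$. As $\ell_j$ is uniform among $\Omega(D/m)$ levels,
\[
\E\,[\Phi(\ell_j-1)-\Phi(\ell_j)]=O(m^2/D).
\]

For a node $v$ of level $\ell_j$, let $\Delta(v)\ge0$ be the average of $\varphi(f)$ over its children minus $\varphi(f(v))$. We claim that
\[
f(v)-f_j(v)\le M\sqrt{2f(v)\Delta(v)} .
\]
The left side is at most zero if $f_0(v)>4Z$ or $f(v)=0$. Otherwise every child $v'$ has $f(v')\le Y$. Then $\Delta(v)/f(v)$ is the relative entropy of the distribution $f(v')/(Mf(v))$ with respect to the uniform distribution on the children. The $\ell_1$ distance between the two is at least $(f(v)-f_j(v))/(Mf(v))$, and Fact~\ref{fact:pinsker} gives the claim.

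Average over $v$ and $\ell_j$, and apply the Cauchy--Schwarz inequality. This gives
\[
\E\,[f_{j-1}(\mathrm{root})-f_j(\mathrm{root})]\le O(Mm/\sqrt D)=O(m^{-5/2}).
\]
Summing over $j$, the nonnegative variable $1-f_m(\mathrm{root})$ has mean $O(m^{-3/2})$. Now apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:near-test}
The test passes only if $\lis\ge(1-6/m)L'$. If $\lis\ge L'$, it passes with probability $1-o(1)$.
\end{lemma}
\begin{proof}
The first claim is the guarantee of the root job. For the second, let $a(v)$ be the last value of the fixed subsequence before $v$, and $b(v)$ its last value up to the end of $v$. Use $-1$ if there is no such value. Say that a job \emph{succeeds} on $v$ if it returns at most $b(v)$ from every start value that is at most $a(v)$.

The job $\Plain(\sigma)$ succeeds whenever $f_0(v)\ge(1+\delta)\sigma$, because following the fixed subsequence loses at most $\delta\sigma$ credit per block. Put $\psi_j(y)=(1-3\delta)^{j+1}y-j\delta$. We show by induction that
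\[
\Count_j(\sigma)\text{ succeeds on }v\text{ whenever }\delta\le\sigma\le\psi_j(f_j(v)).
\]
The case $j=0$ has just been done. For $j\ge1$, we choose a job from the menu for each descendant $v'$ of level $\ell_j$.
\begin{itemize}
\item If $f_0(v')>4Z$, choose $\Plain(\sigma')$ with the largest $\sigma'\in\mathcal D$ that is at most $f_0(v')/(1+\delta)$. Then $\sigma'\ge f_0(v')/(1+\delta)^2\ge Z$, and the job succeeds.
\item Otherwise, if $\psi_{j-1}(f_j(v'))\ge\delta$, choose $\Even_j(\sigma')$ with the largest $\sigma'\in\mathcal D$ that is at most $\psi_{j-1}(f_j(v'))$. Then $\sigma'\le4Z$. The job succeeds by the induction hypothesis for the children of $v'$.
\item Otherwise skip $v'$, and put $\sigma'=0$.
\end{itemize}
In each case $(1-\delta)\sigma'\ge\psi_j(f_j(v'))$. Now follow these choices through the table until the demand is reached. Using a job of demand $z=\sigma'|v'|$ rounds the credit down by at most $\delta z$ and then adds $z$. The new entry is at most $b(v')$. The possible gains add up to at least
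\[
\sum_{v'}\psi_j(f_j(v'))\,|v'|=\psi_j(f_j(v))\,|v|\ge\sigma|v| .
\]
So the demand is reached with an entry that is at most $b(v)$. This completes the induction.

Finally, $\psi_m(1-1/m)\ge1-6/m$, so the second claim follows from Lemma~\ref{lem:even}.
\end{proof}

\section{Deterministic Algorithms with Large Approximation Factors}\label{sec:det}

The bounds of~\cite{GG10,EJ08} are stated for factors $1+\epsilon$. For comparison with Theorem~\ref{thm:main}, we record a version of their cut-and-paste method for large factors.

\begin{theorem}\label{thm:det}
Let $1\le\alpha\le n^{0.49}$. A deterministic one-pass $\alpha$-approximation of $\lis$, for streams of length $n$ with values below $n^2$, needs $\Omega(\sqrt n/\alpha)$ bits.
\end{theorem}
\begin{proof}
Let $t=\lceil9\alpha\sqrt n\rceil$ and $N=t\lfloor n/t\rfloor$. Assign the \emph{rows} $0,\dots,N-1$ to the blocks $0,\dots,t-1$, with $N/t$ rows per block. Block $j$ lists the values $it+j$ of its rows $i$ in decreasing order. Pad the stream with zeros at the end. There are at least $t^N/(N+1)^t$ assignments.

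A uniform assignment arises by cutting a uniform permutation into blocks, and sorting the blocks downwards cannot increase $\lis$. The permutation has an increasing subsequence of length $\ell$ with probability at most $\binom N\ell/\ell!\le(e^2N/\ell^2)^\ell$. So at least half of the assignments have $\lis\le4\sqrt n$.

Suppose the algorithm uses $s$ bits, where $t(s+\log(N+1))+1\le N$. Then at least $(t/2)^N$ of these assignments lead to the same memory state after every block. Within this family some row is placed in at least $t/2$ different blocks, since otherwise the family would be smaller. Take each such block from an assignment that places the row there, and take the other blocks from any member of the family. The resulting stream leads to the same states, so the output is at most $4\sqrt n$. But its $\lis$ is at least $t/2>4\alpha\sqrt n$, a contradiction. Hence $s\ge(N-1)/t-\log(N+1)=\Omega(\sqrt n/\alpha)$.
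\end{proof}

\appendix
\section{Probabilistic and Combinatorial Tools}

The proofs use three standard facts.

\begin{fact}[Chernoff bound]\label{fact:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,B]$, and let $\nu\ge1$. Then $\E X/2-\nu B\le X\le2\,\E X+\nu B$, except with probability $2e^{-\Omega(\nu)}$.
\end{fact}

\begin{fact}[Mirsky's theorem]\label{fact:mirsky}
A finite partially ordered set whose longest chain has length $\ell$ is a union of $\ell$ antichains. In particular, if it has $N$ elements and every antichain has at most $w$ elements, then $\ell\ge N/w$.
\end{fact}

\begin{fact}[Pinsker's inequality]\label{fact:pinsker}
Probability vectors $\mu$ and $\mu'$ satisfy $\sum_i\mu_i\ln(\mu_i/\mu'_i)\ge\frac12\|\mu-\mu'\|_1^2$.
\end{fact}

\end{document}
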